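\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\it #1.}\ }{\hfill\rule{6pt}{6pt}\medskip}
\def\R{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\ep{\epsilon}
\def\m{{\sf m}}
\def\bs{{\boldsymbol\sigma}}
\def\bl{{\boldsymbol\ell}}
\def\bD{{\boldsymbol\Delta}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\dist{{\rm dist}}
\def\tr{{\rm tr}\,}
\def\li{{\rm li}}

\begin{document}

\begin{center}
{\large\bf Square-root cancellation for gradients of lengths and the prime geodesic
theorem for almost every closed hyperbolic surface}
\end{center}
\begin{center}
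Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Selberg trace formula gives the prime geodesic theorem on a closed hyperbolic surface
with error $O(x^{3/4})$. Smaller exponents have been obtained for arithmetic surfaces.
We prove that, in every genus $g\ge2$, almost every surface has error $O(x^{3/4-\delta})$
for some $\delta>0$. The exceptional surfaces form a set of positive Hausdorff codimension
in Teichm\"uller space. The main tool is an estimate of Dolgopyat type, with square-root
cancellation, for exponential sums twisted by the length and by its gradient on
Teichm\"uller space. For the same surfaces we obtain: (a) an asymptotic formula for the
number of closed geodesics in every interval of norms of length slightly less than
$x^{3/4}$; (b) a power saving in the spectral sum $\sum_{r_j\le T}x^{ir_j}$ at $x=T^4$.
\end{abstract}

\section{Introduction and Results}

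\subsection{Introduction}

Counting closed orbits is one of the main uses of spectral estimates for hyperbolic flows.
The main term has been understood since Huber and Margulis, and the remaining problem is
the size of the error. The basic example is the geodesic flow on a closed oriented
hyperbolic surface $X$. For an oriented closed geodesic $\gamma$, let $\ell(\gamma)$ be its
length and $\Lambda(\gamma)$ the length of the underlying primitive geodesic. Write the
eigenvalues of the Laplacian as $s_j(1-s_j)=\frac14+r_j^2$, and set
$$\Psi_X(x)=\sum_{\ell(\gamma)\le\log x}\Lambda(\gamma),\qquad
E_X(x)=\Psi_X(x)-\sum_{1/2<s_j\le1}\frac{x^{s_j}}{s_j}.$$
It is conjectured that $E_X(x)=O(x^{1/2+\ep})$. Earlier work falls into four groups.

\medskip

(a) Dolgopyat's estimates for Ruelle transfer operators \cite{D} were used by Pollicott and
Sharp \cite{PS} to get an exponentially small relative error on negatively curved surfaces.
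Stoyanov \cite{St1}, \cite{St2} developed such estimates for contact Anosov flows in any
dimension, and Tsujii and Zhang \cite{TZ} treated smooth mixing Anosov flows in dimension
three. In these works the exponent of the error is unspecified. The question of how small
it can be, left open by Theorem 1.2 of \cite{St1}, is the starting point of this paper.

\medskip

(b) In constant curvature the trace formula gives $E_X(x)=O(x^{3/4})$. This is due to
Selberg, Huber, Hejhal and Randol; see \cite{Ra} and \cite{Bu}. To lower the exponent one
needs cancellation in $\sum_{r_j\le T}x^{ir_j}$ when $x$ is close to $T^4$
(see \cite{Iw}, \cite{PR}).

\medskip

(c) For the modular surface such cancellation was found by Iwaniec \cite{Iw}, who obtained
the exponent $35/48+\ep$. Among the later improvements are $7/10+\ep$ by Luo and Sarnak
\cite{LS} and $25/36+\ep$ by Soundararajan and Young \cite{SY}. Koyama \cite{Ko} treated
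compact arithmetic surfaces, and Acosta Reche \cite{AR} has recently improved the exponent
for all congruence groups in indefinite quaternion algebras over ${\mathbb Q}$. These
proofs use Kloosterman sums or $L$-functions.

\medskip

(d) For a general closed surface the exponent can be lowered by omitting a set of values
of $x$ of finite logarithmic measure \cite{Av}. Random surfaces of genus tending to
infinity were studied by Wu and Xue \cite{WX} and by Rudnick \cite{Ru}. We know of no
earlier published bound with exponent below $3/4$, valid for all $x$, on a fixed
non-arithmetic closed surface.

\medskip

Here we obtain such a bound for {\bf almost every surface of every genus}.

\subsection{Statement of results}

Let $\cT_g$ be the Teichm\"uller space of closed surfaces of genus $g$. Its dimension is
$6g-6$.

\begin{theorem}\label{main}
Let $g\ge2$. There is a subset of $\cT_g$ of Hausdorff dimension at most
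$6g-6-\frac1{100}$ such that for every surface $X$ outside it there is $\delta>0$ with
\begin{equation}\label{err}
E_X(x)=O_X(x^{3/4-\delta}),\qquad x\to\infty .
\end{equation}
The number $\delta$ can be taken constant on each compact subset of $\cT_g$.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ satisfy \eqref{err} with $0<\delta<1/4$. Then:

{\rm (a)} The number of primitive oriented closed geodesics of length at most $\log x$ is
$$\sum_{1/2<s_j\le1}\li(x^{s_j})+O(x^{3/4-\delta}).$$

{\rm (b)} $\Psi_X(x+y)-\Psi_X(x)\sim y$ as $x\to\infty$, uniformly for
$x^{3/4-\delta/2}\le y\le x$.

{\rm (c)} For $T\ge2$ and $x\ge e^2$ we have
$\sum_{0\le r_j\le T}x^{ir_j}=O(x^{1/4-\delta}\,T\log T)$.
\end{corollary}

The proof needs only six parameters. It gives the following more general statement, which
applies for example to hyperelliptic surfaces of any genus.

\begin{theorem}\label{sub}
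Let $\cN$ be a $C^\infty$ submanifold of $\cT_g$ of dimension $d\ge6$. Then \eqref{err}
holds for all $X\in\cN$ outside a set of Hausdorff dimension at most $d-\frac1{100}$, with
$\delta>0$ constant on compact subsets of $\cN$.
\end{theorem}

We do not prove \eqref{err} for every surface, and the method does not identify any
particular surface for which it holds. We do not compute $\delta$. It is small, so the
conjectured exponent $1/2$ is not approached.

\subsection{Plan of the work and comments on the proof of Theorem \ref{sub}}

Write $x=e^t=T^4$. The task is to bound the sum of $e^{i\lambda\ell(\gamma)}$ over
geodesics of length $t+O(1)$, for $\lambda$ of size about $T$. The trace formula gives
$T^{3+o(1)}$, and we need $T^{3-\delta}$. The mean square of this sum over $\lambda$ and
over a small cube in $\cN$ is controlled by the number of pairs $\gamma,\gamma'$ with
$$|\ell(\gamma)-\ell(\gamma')|\le1/U,\qquad|\nabla\ell(\gamma)-\nabla\ell(\gamma')|\le1/\rho .$$
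Here $\nabla$ is the gradient on $\cN$. The natural choice is $U=T$, but the count only
increases if we take $U$ smaller. The frequencies at which the length dominates then
contribute about $U^2T^4$, which is less than the critical value $T^6$. The remaining
frequencies contribute about $T^8U^{-1}\rho^{-d}$, provided the gradients are well
distributed at the scale $1/\rho$. So we need $\rho^d>T$. This is an exponentially fine
scale with a prescribed exponent, and an unspecified spectral gap cannot reach it.

The central result is Theorem \ref{sqrt}, which gives square-root cancellation in sums of
$e^{i(\lambda\ell+\xi\cdot\nabla\ell)}$ after the removal of an exponentially small
proportion of the terms. We slide a window along the word that codes an orbit. Each move of
the window is a matrix of bounded size. It is close to a Fourier matrix unless
$\xi\cdot\nabla\ell$, evaluated on the window, is close to $\lambda$. This quantity behaves
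like a random walk, so for most words that happens rarely.

Sections 2 and 3 contain the coding, the estimates for a single move, and the statement of
the non-integrability lemma. Theorem \ref{sqrt} is proved in Sect.~4, the pairs are counted
in Sect.~5, and the main results are proved in Sect.~6. The non-integrability lemma is
proved in Sect.~7, and a technical lemma is left to the Appendix.

Several ideas come from elsewhere. The use of temporal distances to get cancellation is due
to Dolgopyat \cite{D}. For $\xi=0$, Theorem \ref{sqrt} is a symbolic form of the bound
given by spectral theory; compare \cite{Ts}. Multiplying norms over blocks of scales is
familiar from fractal uncertainty principles \cite{DJ}. The splitting in Lemma \ref{stems}
into a part small in $L^1$ and a part bounded in $L^2$ resembles that in \cite{GIOW}. The
derivative of the length is the Margulis invariant \cite{GM}.

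\section{Preliminaries}

Theorem \ref{sub} is local. Fix a chart $\Omega\subset\R^d$ of $\cN$, with $\Omega$ a ball,
and a closed cube $K\subset\Omega$. Let $\Gamma$ be the fundamental group of the surface.
The holonomy of $X_\tau$, $\tau\in\Omega$, lifts to a representation
$\gamma\mapsto\gamma_\tau\in SL(2,\R)$ that is smooth in $\tau$. We usually omit $\tau$
from the notation. The letters $C,c$ denote positive constants that may change from line
to line. They are uniform for $\tau$ near $K$, and do not depend on the parameters
$L,r,\ep$ introduced later.

For a function $f$ of $\tau$, the bold letter denotes $(f,\nabla f)\in\R^{d+1}$. Thus for a
frequency $\zeta=(\lambda,\xi)\in\R\times\R^d$ we have
$\zeta\cdot\bl(\gamma)=\lambda\ell(\gamma)+\xi\cdot\nabla\ell(\gamma)$. With $\|\cdot\|$ the
Hilbert--Schmidt norm, set
$$\sigma(\gamma)=\log\|\gamma_\tau\|^2=\log\big(2\cosh\dist(i,\gamma_\tau i)\big),\qquad
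N_\gamma=\gamma_\tau/\|\gamma_\tau\| .$$
Then $\sigma\ge\log2$ and $\det N_\gamma=e^{-\sigma(\gamma)}$.

Fix a finite symmetric generating set of $\Gamma$. By Cannon's theorem (\cite{Ca};
\cite{GH}, Ch.~9) there is a finite directed graph with a root, whose edges are labelled by
generators, with the following property. Reading labels gives a bijection from the paths
starting at the root onto $\Gamma$, and the labels of each such path form a geodesic word.
We may assume that every vertex can be reached from the root.

A {\it letter} is an edge of this graph, and a {\it word} is any finite sequence of
letters. We write $|w|$ for the number of letters of $w$, and use the same symbol for a word
and the element of $\Gamma$ that it represents. A path is determined by its first vertex
and its group element. The orbit of $i$ in the upper half-plane $\HH$ is uniformly
separated, so
\begin{equation}\label{count}
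\#\{\mbox{paths }w:\sigma(w)\le u\}\le Ce^u .
\end{equation}

Call a word {\it straight} if each subword of at most $k_0$ letters is geodesic in
$\Gamma$. All paths are straight. We fix $k_0$ so large that straight words are uniform
quasi-geodesics, which is possible in a hyperbolic group \cite{GH}. By the Morse lemma, if
$w=\alpha\beta$ is straight then
\begin{equation}\label{add}
c|w|-C\le\sigma(w)\le C|w|+C,\qquad|\sigma(\alpha\beta)-\sigma(\alpha)-\sigma(\beta)|\le C .
\end{equation}

A path $\gamma$ from the root is {\it cyclic} if $|\gamma|\ge k_0$ and $\gamma\gamma$ is
straight. Then all powers of $\gamma$ are straight, so $\ell(\gamma)=\sigma(\gamma)+O(1)$.
An element of minimal word length in its conjugacy class is cyclic if this length is at
least $k_0$. We fix one cyclic representative for each closed geodesic, apart from finitely
many short ones.

The next lemma is proved in the Appendix.

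\begin{lemma}\label{der}
{\rm (a)} $|\nabla N_\gamma|\le C$ and $|\nabla\sigma(\gamma)|\le C\sigma(\gamma)$ for all
$\gamma\in\Gamma$.

{\rm (b)} If $\alpha\beta$ is straight, then
$|\bs(\alpha\beta)-\bs(\alpha)-\bs(\beta)|\le C$.

{\rm (c)} $|\nabla^k\ell(\gamma)|\le C_k\,\ell(\gamma)^k$ for all $k\ge1$ and $\gamma\ne1$.
\end{lemma}

We use two standard tools. The first is the double large sieve (\cite{BI}, Lemma 2.4). Let
$x_\alpha,y_\beta\in[-C,C]$ and $M=\max(1,|\kappa|)$. Suppose that each interval of length
$1/M$ contains at most $n_1$ of the $x_\alpha$ and at most $n_2$ of the $y_\beta$. Then
\begin{equation}\label{sieve}
\big\|(e^{2i\kappa x_\alpha y_\beta})_{\alpha,\beta}\big\|_{\ell^2\to\ell^2}\le C(Mn_1n_2)^{1/2}.
\end{equation}
For the second, let $\m$ be a finite positive measure on a Euclidean space. Let
$B=\{|\zeta_j|\le R_j\}$ be a box and $B^*=\{|z_j|\le1/R_j\}$ the dual box. Then
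\begin{equation}\label{fejer}
\m(z+B^*)\le\frac C{|B|}\int_B|\widehat\m|,\qquad
(\m\times\m)\{z-z'\in B^*\}\asymp\frac1{|B|}\int_B|\widehat\m|^2 .
\end{equation}
The same holds with $B^*$ replaced by $3B^*$. To see this, majorize a box by a non-negative
Schwartz function whose Fourier transform is supported in the dual box.

\section{Temporal distances and non-integrability}

\subsection{Estimates for temporal distances}

For a straight word $\alpha\mu\beta$ define the {\it temporal distance}
$$\Delta(\alpha,\mu,\beta)=\sigma(\alpha\mu\beta)-\sigma(\alpha\mu)-\sigma(\mu\beta)+\sigma(\mu).$$
It satisfies
\begin{equation}\label{cocycle}
\Delta(\alpha'\alpha,\mu,\beta)=\Delta(\alpha,\mu,\beta)+\Delta(\alpha',\alpha\mu,\beta).
\end{equation}

On the open set of triples of real $2\times2$ matrices with $PNQ\ne0$, consider the smooth
function
$$\log\frac{\|PNQ\|^2\,\|N\|^2}{\|PN\|^2\,\|NQ\|^2}.$$
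It vanishes when $N$ has rank one. Since $\det$ is a submersion away from $0$, the function
equals $\det N\cdot\Phi(P,N,Q)$ with $\Phi$ smooth. Hence
$$\Delta(\alpha,\mu,\beta)=e^{-\sigma(\mu)}\Phi(N_\alpha,N_\mu,N_\beta).$$
By \eqref{add} we have $\|N_\alpha N_\mu N_\beta\|\ge c$, so the argument of $\Phi$ stays
in a fixed compact subset of its domain.

For $\zeta=(\lambda,\xi)\ne0$ set
$$\kappa_\zeta(\mu)=e^{-\sigma(\mu)}\big(\lambda-\xi\cdot\nabla\sigma(\mu)\big),\qquad
H_\zeta(\mu)=|\kappa_\zeta(\mu)|+e^{-\sigma(\mu)}|\xi| .$$
Differentiating in $\tau$ gives
\begin{equation}\label{phase}
\zeta\cdot\bD(\alpha,\mu,\beta)=\kappa_\zeta(\mu)\,\Phi(N_\alpha,N_\mu,N_\beta)
+e^{-\sigma(\mu)}\,\xi\cdot\nabla\big[\Phi(N_\alpha,N_\mu,N_\beta)\big].
\end{equation}
The last gradient is bounded by Lemma \ref{der}(a). Therefore
\begin{equation}\label{size}
|\zeta\cdot\bD(\alpha,\mu,\beta)|\le CH_\zeta(\mu),\qquad
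|\bD(\alpha,\mu,\beta)|\le C\sigma(\mu)e^{-\sigma(\mu)} .
\end{equation}

Let $\nu'=\alpha\nu$ or $\nu'=\nu\alpha$ be straight. By Lemma \ref{der},
$|\nabla\sigma(\nu')-\nabla\sigma(\nu)|\le C\sigma(\alpha)$. So the values of
$|\lambda-\xi\cdot\nabla\sigma|+|\xi|$ at $\nu$ and $\nu'$ agree up to a factor
$C\sigma(\alpha)$, and
\begin{equation}\label{Hmove}
\big|\log H_\zeta(\nu')-\log H_\zeta(\nu)+\sigma(\alpha)\big|\le\log\sigma(\alpha)+C .
\end{equation}
Comparing with the empty word gives, for every straight $\nu$,
\begin{equation}\label{Hsize}
\big|\log H_\zeta(\nu)-\log|\zeta|+\sigma(\nu)\big|\le\log\sigma(\nu)+C .
\end{equation}

When $H_\zeta$ is bounded, the two outer variables can be separated at bounded cost.

\begin{lemma}\label{sep}
There are countably many functions $e_j$ of modulus one on $\Gamma$, and numbers
$b_{jj'}\ge0$ with $\sum b_{jj'}\le C$, such that if $H_\zeta(\nu)\le2$ and
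$\alpha\nu\beta$ is straight, then
$$e^{i\zeta\cdot\bD(\alpha,\nu,\beta)}=\sum_{j,j'}c_{jj'}(\nu,\zeta)\,e_j(\alpha)\,e_{j'}(\beta),
\qquad|c_{jj'}(\nu,\zeta)|\le b_{jj'} .$$
\end{lemma}

\begin{proof}
The vectors $J_\gamma=(N_\gamma,\nabla N_\gamma)$ lie in a fixed cube. By \eqref{phase},
for fixed $\nu$ and $\zeta$ the left side is a smooth function of $(J_\alpha,J_\beta)$.
Its derivatives of each order are bounded, uniformly in $\nu,\zeta,\tau$, on the part of
the doubled cube where $\|N_\alpha N_\nu N_\beta\|\ge c/2$. Multiply it by a fixed cut-off
function of $\|N_\alpha N_\nu N_\beta\|$ and by a cut-off for the doubled cube. Then expand
in a Fourier series in $(J_\alpha,J_\beta)$.
\end{proof}

When the first term in \eqref{phase} dominates, we get a Fourier matrix.

\begin{lemma}\label{gate}
Let $\mu$ be a path with $\sigma(\mu)$ larger than a suitable constant, and let $u,v\ge1$.
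Let $\alpha$ and $\beta$ range over sets of paths such that $\sigma(\alpha)\le u$,
$\sigma(\beta)\le v$ and $\alpha\mu\beta$ is straight. Set
$M=\max(1,|\kappa_\zeta(\mu)|)$. Then the matrix
$(e^{i\zeta\cdot\bD(\alpha,\mu,\beta)})_{\alpha,\beta}$ has operator norm at most
$$C\Big[M\Big(\frac{e^u}M+u\Big)\Big(\frac{e^v}M+v\Big)\Big]^{1/2}
+Ce^{(u+v)/2}e^{-\sigma(\mu)}(|\xi|+M).$$
\end{lemma}

\begin{proof}
Write $N_\mu=O_1\,{\rm diag}(a,b)\,O_2$, with rotations $O_1,O_2$ and $a\ge b>0$. Thus
$a^2+b^2=1$ and $ab=e^{-\sigma(\mu)}$. Set $P=(\alpha O_1)^{\top}(\alpha O_1)$ and
$Q=(O_2\beta)(O_2\beta)^{\top}$. A direct calculation gives
$$e^{\Delta(\alpha,\mu,\beta)}=1+ab\,\frac{2P_{12}Q_{12}+ab(P_{11}-P_{22})(Q_{11}-Q_{22})}
{(a^2P_{11}+b^2P_{22})(a^2Q_{11}+b^2Q_{22})}.$$
By \eqref{add}, the factors in the denominator are at least $c\|\alpha\|^2$ and
$c\|\beta\|^2$. Since $b$ is small, $P_{11}\asymp\|\alpha\|^2$ and
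$Q_{11}\asymp\|\beta\|^2$. So the numbers $x_\alpha=P_{12}/P_{11}$ and
$y_\beta=Q_{12}/Q_{11}$ are bounded, and $\Phi=2x_\alpha y_\beta+O(e^{-\sigma(\mu)})$.
By \eqref{phase},
$$\zeta\cdot\bD(\alpha,\mu,\beta)=2\kappa_\zeta(\mu)\,x_\alpha y_\beta
+O\big(e^{-\sigma(\mu)}(|\xi|+M)\big).$$
By \eqref{count}, the error accounts for the second term in the statement.

The point $O_1^{-1}\alpha^{-1}i\in\HH$ equals $-x_\alpha+i/P_{11}$. These points are
uniformly separated for distinct group elements, and their imaginary parts lie in
$[e^{-u},C]$. Over an interval of length $1/M$ there are $O(1+1/(My))$ of them with
imaginary part in $[y,2y]$. So the interval contains $O(e^u/M+u)$ of the $x_\alpha$.
The same argument applies to $y_\beta$, because $-y_\beta+i/Q_{11}$ is the image of
$O_2\beta i$ under $z\mapsto-1/z$. Now use \eqref{sieve}.
\end{proof}

The next lemma passes from closed orbits to orbit segments.

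\begin{lemma}\label{close}
If $f$ is a prefix of a cyclic path $\gamma$, then
$$|\bl(\gamma)-\bs(\gamma f)+\bs(f)|\le C\sigma(f)e^{-\sigma(f)} .$$
\end{lemma}

\begin{proof}
Write $\gamma^k=f\beta$. Then
$\sigma(\gamma^{k+1})-\sigma(\gamma^k)=\sigma(\gamma f)-\sigma(f)+\Delta(\gamma,f,\beta)$.
Diagonalizing $\gamma_\tau$ shows that the left side tends to $\ell(\gamma)$ in $C^1$ as
$k\to\infty$. Apply \eqref{size}.
\end{proof}

\subsection{Non-integrability}

The following lemma says that for most words the two terms in $\kappa_\zeta$ rarely cancel.
Subwords at different positions are counted separately. The proof is in Sect.~7.

\begin{lemma}\label{ld}
For all $A\ge1$ and $\ep>0$ there is $\delta>0$ such that the following holds for all
sufficiently large $L$. Let $\tau\in K$, let $\theta\in\R^d$ be a unit vector, and let
$z\in\R$, $n_0\ge\ep L$ and $n\le6L$. Then at most $e^{n-\delta L}$ paths $w$ with
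$\sigma(w)\le n$ have $\ep L$ or more subwords $\nu$ such that
\begin{equation}\label{res}
|\sigma(\nu)-n_0|\le A,\qquad|\theta\cdot\nabla\sigma(\nu)-z|\le A .
\end{equation}
\end{lemma}

\section{Square-root cancellation}

From now on $L$ is large and $T=e^L$. Fix a smooth compactly supported function
$\chi:\R\to[0,1]$ equal to $1$ on $[-C_0,C_0]$. Here $C_0\ge5$ exceeds the change in
$\sigma$ caused by adding one letter to a word.

A {\it frame} consists of the following data:
\begin{itemize}
\item straight words $p,q$ with $\sigma(p),\sigma(q)\le5L$;
\item a number $n\in[3L/2,5L]$;
\item the set $\cW$ of all paths $w$ whose first $k_0$ letters and last $k_0$ letters lie
in two prescribed sets, where we require that $pwq$ is straight for every $w\in\cW$.
\end{itemize}
Set $\chi_n(w)=\chi(\sigma(pwq)-\sigma(p)-\sigma(q)-n)$. On the support of $\chi_n$ we have
$\sigma(w)=n+O(1)$. Given a frequency $\zeta_0$, the {\it head} of $w$ is its shortest
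prefix with $\sigma\ge\log|\zeta_0|-2\log L$. There are $O(|\zeta_0|)$ possible heads.

\begin{theorem}\label{sqrt}
For every $\ep\in(0,1)$ there is $\delta_0>0$ such that the following holds for all
sufficiently large $L$. Let $\tau\in K$ and let $\zeta_0=(\lambda_0,\xi_0)$ satisfy
$T^\ep\le|\zeta_0|\le T^{1.1}$. Then there is a set $\cE$ of paths with these properties.

{\rm (a)} For every $n\le6L$, at most $e^nT^{-\delta_0}$ paths $w\in\cE$ have
$\sigma(w)\le n$. If $|\lambda_0|\ge L^2|\xi_0|$, then $\cE$ is empty.

{\rm (b)} For every frame, every set $\cA$ of heads and every $\zeta$ with
$|\zeta-\zeta_0|\le|\zeta_0|L^{-3}$,
$$\Big|\sum_{w\in\cW\setminus\cE,\ {\rm head}(w)\in\cA}\chi_n(w)\,e^{i\zeta\cdot\bs(pwq)}\Big|
\le T^\ep\,e^{n/2}\,|\cA|^{1/2}.$$
\end{theorem}

The proof takes the rest of this section. Let $r$ be a large constant, to be chosen in
terms of $\ep$. We assume that $L$ is large in terms of $r$ and $\ep$, and write
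$H=H_{\zeta_0}$.

\subsection{Choice of windows}

Given a path $w$, let $\nu_0$ be its shortest prefix with $H(\nu_0)\le1$. By \eqref{Hsize}
it exists if $\sigma(w)\ge1.2L$. Suppose that the subword $\nu_{k-1}$ has been defined.
Write $\nu_{k-1}=\alpha_k\mu_k$, where $\alpha_k$ is the shortest prefix with
$\sigma(\alpha_k)\ge r$. Let $\beta_k$ be the shortest, possibly empty, word following
$\mu_k$ in $w$ such that $H(\mu_k\beta_k)\le1$, and set $\nu_k=\mu_k\beta_k$. Stop when
there is no such $\beta_k$. We obtain {\it windows} $\nu_0,\dots,\nu_m$ and a decomposition
$$w=\alpha_1\cdots\alpha_m\,\nu_m\,\beta_* .$$

By \eqref{Hmove} and the minimality of $\alpha_k$ and $\beta_k$,
\begin{equation}\label{steps}
\sigma(\alpha_k)\le r+C,\qquad H(\mu_k)\le Cre^r,\qquad
e^{\sigma(\beta_k)}\le Cr\max(1,H(\mu_k))\le e^{2r}.
\end{equation}
In the same way $\sigma(\beta_*)\le2r$.

Next, $c\le H(\nu_k)\le1$ for all $k$. If $k=0$ or $\beta_k$ is non-empty, the lower bound
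follows from minimality. Otherwise $H(\nu_k)=H(\mu_k)\ge H(\nu_{k-1})$ by \eqref{Hmove}.
So \eqref{Hsize} gives
\begin{equation}\label{win}
\sigma(\nu_k)=\log|\zeta_0|+O(\log L),\qquad\sigma(\nu_k)\ge\log|\zeta_0|-2\log L .
\end{equation}
In particular the head of $w$ is a prefix of $\nu_0$. Each window has at least $c\ep L$
letters, and the windows advance by $O(r)$ letters at a time. Hence any $\sqrt L$
consecutive letters of $w$ before $\beta_*$ lie in a single window.

Call the step $k$ {\it bad} if $e^{-\sigma(\mu_k)}|\xi_0|>e^{-2r}$, and {\it good}
otherwise. Let $\cE$ be the set of paths with more than $\ep L/(8r)$ bad steps. Since
$H(\nu_{k-1})\le1$, at a bad step we have
$$|\xi_0|\le e^{\sigma(\nu_{k-1})}\le Ce^{3r}|\xi_0|,\qquad
|\lambda_0-\xi_0\cdot\nabla\sigma(\nu_{k-1})|\le Ce^{3r}|\xi_0| .$$
As $|\nabla\sigma(\nu_{k-1})|\le CL$, this is impossible when $|\lambda_0|\ge L^2|\xi_0|$.
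In the other case $\log|\xi_0|\ge\ep L/2$, and $\nu_{k-1}$ satisfies \eqref{res} with
$$n_0=\log|\xi_0|,\qquad\theta=\xi_0/|\xi_0|,\qquad z=\lambda_0/|\xi_0|,\qquad A=Ce^{3r}.$$
Lemma \ref{ld}, with $\ep/(8r)$ in place of $\ep$, proves part (a).

\subsection{Reduction to one type}

We turn to part (b), and assume that $\cA$ is non-empty. The {\it type} of $w$ is the list
consisting of $m$, $|\nu_0|$, all $|\alpha_k|$ and $|\beta_k|$, the set of bad steps, and
the word $\beta_*$. It determines whether $w\in\cE$.

Only the types of paths $w\in\cW\setminus\cE$ with $\chi_n(w)\ne0$ matter. For these,
\eqref{add} gives $n+C\ge m(r-C)+\sigma(\nu_m)$. By \eqref{win},
\begin{equation}\label{m}
m\le CL/r,\qquad mr\le n-\log|\zeta_0|+CL/r .
\end{equation}
Each step has $O(r^2)$ possible entries in the list, so there are at most
$\exp(CL\log r/r)$ such types. Fix one, and let $\cW'$ be the set of all $w\in\cW$ of this
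type with head in $\cA$. All paths in $\cW'$ have the same number of letters, which is at
most $CL$.

We remove $\chi_n$ by Fourier inversion, which shifts $\lambda$. Since $\widehat\chi$ is a
Schwartz function and $|\zeta_0|\ge T^\ep$, the shifts larger than $|\zeta_0|L^{-3}$
contribute $O(1)$. It remains to bound
$$S=\sum_{w\in\cW'}e^{i\zeta\cdot\bs(pwq)}\qquad\mbox{for }|\zeta-\zeta_0|\le2|\zeta_0|L^{-3}.$$
For a subword $\nu$ of $pwq$ we have $|\nabla\sigma(\nu)|\le CL$, and
$e^{-\sigma(\nu)}|\zeta_0|\le CL\,H(\nu)$ by \eqref{Hsize}. Using also \eqref{steps}, we get
\begin{equation}\label{stable}
\tfrac12H(\nu)\le H_\zeta(\nu)\le2H(\nu),\qquad
e^{-\sigma(\mu_k)}|\xi|\le2e^{-2r}\ \mbox{ at good steps.}
\end{equation}

Let $\cV_k$ be the set of words that occur as $\nu_k$ for some $w\in\cW'$. The positions of
the windows and the word $\beta_*$ are fixed. Each condition in the definition of $\cW'$
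then involves only one window. Therefore {\bf $\cW'$ is in bijection with the set of all
sequences $(\nu_k)_{k=0}^m$, $\nu_k\in\cV_k$, that agree on the overlaps $\mu_k$}.

\subsection{Simplifying the phase}

Call a function on $\cW'$ {\it simple} if it has the form $\prod_{k=0}^m\varphi_k(\nu_k)$
with $|\varphi_k|\le1$. Let $\|F\|_*$ be the infimum of $\sum|c_j|$ over all
representations $F=\sum c_jF_j$ with $F_j$ simple. This norm is submultiplicative.

Set $A_k=p\alpha_1\cdots\alpha_k$ and $\beta_{m+1}=\beta_*q$. Since
$A_k\nu_k=A_{k-1}\nu_{k-1}\beta_k$, the definition of $\Delta$ gives
\begin{align}
\bs(pwq)={}&\bs(p\nu_0)+\sum_{k=1}^m\big[\bs(\nu_k)-\bs(\mu_k)\big]
+\bs(\nu_m\beta_{m+1})-\bs(\nu_m)\nonumber\\
&+\sum_{k=1}^m\bD(\alpha_k,\mu_k,\beta_k)+\sum_{k=0}^m\bD(A_k,\nu_k,\beta_{k+1}).\label{tele}
\end{align}
The first line contributes a simple factor to $e^{i\zeta\cdot\bs(pwq)}$. We show that the
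last sum contributes a factor of small norm.

Let $A_k'$ consist of the last $\lfloor\sqrt L\rfloor$ letters of $A_k$, or of all of $A_k$
if it is shorter. By \eqref{cocycle},
$$\sum_{k=0}^m\zeta\cdot\bD(A_k,\nu_k,\beta_{k+1})
=\sum_{k=0}^m\zeta\cdot\bD(A_k',\nu_k,\beta_{k+1})+F,$$
where $F$ is a sum of $O(L^2)$ terms $\zeta\cdot\bD(a,\omega\nu_k,\beta_{k+1})$. In each
term $a$ is a letter, $a\omega$ is a suffix of $A_k$, and $|\omega|\ge\lfloor\sqrt L\rfloor$.

The letters of $A_k'$ that are not fixed lie in one window, and the same holds for
$\beta_{k+1}$. By Lemma \ref{sep} and \eqref{stable},
$$\big\|e^{i\zeta\cdot\bD(A_k',\nu_k,\beta_{k+1})}\big\|_*\le C .$$

By \eqref{size} and \eqref{Hmove}, a term of $F$ has modulus at most $CLe^{-\sigma(\omega)}$.
Hence $|F|\le e^{-c\sqrt L}$. To bound the norm of a term, split it according to the values
of $a$, $\omega$ and $\beta_{k+1}$. The indicator function of prescribed letters at
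prescribed positions is simple, and what remains is a function of $\nu_k$. Each value of
$\omega$ is a fixed word followed by a path, so $\sum_\omega e^{-\sigma(\omega)}\le CL$ by
\eqref{count} and \eqref{add}. Thus each term has norm at most $Ce^{2r}L^2$, and
$\|F\|_*\le L^5$.

Replace $e^{iF}$ by its Taylor polynomial of degree $\lceil L^{3/4}\rceil$. The error is at
most $\exp(-cL^{5/4})$ for each $w$, so $S$ changes by $O(1)$. The polynomial has norm
$e^{o(L)}$. We conclude that
\begin{equation}\label{reduce}
|S|\le C^{m+1}e^{o(L)}\sup\Big|\sum_{w\in\cW'}\ \prod_{k=0}^m\varphi_k(\nu_k)
\prod_{k=1}^me^{i\zeta\cdot\bD(\alpha_k,\mu_k,\beta_k)}\Big|+O(1),
\end{equation}
where the supremum is over all functions with $|\varphi_k|\le1$.

\subsection{$L^2$ estimates}

Define functions $f_k$ on $\cV_k$ by $f_0=\varphi_0$ and
$$f_k(\mu\beta)=\varphi_k(\mu\beta)\sum_{\alpha:\ \alpha\mu\in\cV_{k-1}}
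e^{i\zeta\cdot\bD(\alpha,\mu,\beta)}f_{k-1}(\alpha\mu),$$
where $\alpha,\mu,\beta$ have the numbers of letters prescribed by the type. The sum in
\eqref{reduce} equals $\sum_{\nu\in\cV_m}f_m(\nu)$.

The operator $f_{k-1}\mapsto f_k$ is a direct sum over $\mu$ of matrices as in Lemma
\ref{gate}, followed by multiplication by $\varphi_k$. At any step its $\ell^2$ norm is at
most $e^{2r}$, by \eqref{count} and \eqref{steps}. At a good step, \eqref{steps} and
\eqref{stable} show that Lemma \ref{gate} applies with
$$u=r+C,\qquad M\le Cre^r,\qquad e^v=CrM,\qquad e^{-\sigma(\mu)}(|\xi|+M)\le3e^{-2r}.$$
So the norm at a good step is at most $r^Ce^{r/2}$.

By \eqref{count} and \eqref{win}, $|\cV_0|\le L^C|\cA|$ and $|\cV_m|\le L^C|\zeta_0|$. The
bad steps contribute a factor at most $T^{\ep/4}$. Using \eqref{m}, we get
\begin{align*}
\Big|\sum_{\nu\in\cV_m}f_m(\nu)\Big|
&\le L^C|\cA|^{1/2}|\zeta_0|^{1/2}\,(r^Ce^{r/2})^m\,T^{\ep/4}\\
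&\le\exp(CL\log r/r)\,T^{\ep/4}e^{n/2}|\cA|^{1/2}.
\end{align*}
The factor in \eqref{reduce} and the number of types are also at most $\exp(CL\log r/r)$.
Choosing $r$ with $C\log r/r<\ep/2$ completes the proof of Theorem \ref{sqrt}.
\hfill\rule{6pt}{6pt}

\section{Distribution of lengths and their gradients}

Let $t$ be a large integer, and set
$$L=t/4,\qquad T=e^L,\qquad U=T^{0.96},\qquad\rho=T^{1.12/d}.$$
The assumption $d\ge6$ gives
\begin{equation}\label{six}
\rho\le T^{0.187},\qquad\rho^{d+4}\le T^{1.867}=U^2\,T^{-0.053}.
\end{equation}
Fix $\tau_0\in K$. All quantities are evaluated at $\tau_0$ unless we say otherwise.

A {\it stem} is a path from the root with $\sigma\ge2\log U$, no proper prefix of which has
this property. There are $O(U^2)$ stems. Write each stem as $pwq$, where $p$ is its shortest
prefix and $q$ its shortest suffix with $\sigma\ge\log\rho+2\log L$. We call $p,q$ the
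{\it ends} of the stem. By \eqref{count},
\begin{equation}\label{ends}
\sum_{p,q}e^{-\sigma(p)-\sigma(q)}\le C .
\end{equation}

\begin{lemma}\label{stems}
There is $\delta_1\in(0,0.05)$ such that, for all large $t$ and all $\tau_0\in K$, there is
a set $\cB$ of at most $U^2T^{-\delta_1}$ stems with the following property. For any ends
$p,q$ and any ball $B\subset\R^{d+1}$ of radius $1/\rho$,
$$\#\{\mbox{stems }pwq\notin\cB:\ \bs(pwq)\in B\}
\le CT^{0.001}\,U^2e^{-\sigma(p)-\sigma(q)}\rho^{-d-1}.$$
\end{lemma}

\begin{proof}
Fix $p,q$. Let $n=2\log U-\sigma(p)-\sigma(q)$, and let $\cW$ be the set of $w$ with
$|w|\ge k_0$ such that $pwq$ is a path. By \eqref{six} this is a frame. Let $\m$ be the
measure with mass $\chi_n(w)$ at $\bs(pwq)$ for each $w\in\cW$. Its total mass is $O(e^n)$,
and each stem with ends $p,q$ has weight $1$.

Take a Schwartz function $\phi\ge0$ on $\R^{d+1}$ with $\phi\ge1$ on the ball of radius $2$
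and with $\widehat\phi$ supported in the unit ball. Set
$$D=\m*\big(\rho^{d+1}\phi(\rho\,\cdot)\big),\qquad\ep=\frac1{1000(d+2)},\qquad Y=T^{0.001}e^n .$$
By a partition of unity, write $\widehat\phi(\zeta/\rho)=\psi_0+\sum_{j\ge1}\psi_j$ with at
most $L^C$ terms. Here $\psi_0$ is bounded and supported in $|\zeta|\le2T^\ep$. Each other
$\psi_j$ is a bump function adapted to a ball $|\zeta-\zeta_j|\le|\zeta_j|L^{-3}$ with
$T^\ep\le|\zeta_j|\le\rho$, so its inverse Fourier transform satisfies
$\|\check\psi_j\|_1\le C$.

Write $\m=\m_j'+\m_j''$, where $\m_j''$ comes from the set $\cE$ that Theorem \ref{sqrt}
assigns to $\zeta_j$. Then $D=D_0+D_1+D_2$, where
$$D_0=\m*\check\psi_0,\qquad D_1=\sum_{j\ge1}\m_j''*\check\psi_j,\qquad
D_2=\sum_{j\ge1}\m_j'*\check\psi_j .$$
Trivially $\|D_0\|_\infty\le CT^{(d+1)\ep}e^n\le Y/3$. Theorem \ref{sqrt} and Plancherel's
theorem give
$$\|D_1\|_1\le L^Ce^nT^{-\delta_0},\qquad\|D_2\|_2^2\le L^CT^{2\ep}e^n\rho^{d+2}.$$
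At a point where $D>Y$, one of $|D_1|$, $|D_2|$ is at least $D/3$. So
$D\le3|D_1|+9|D_2|^2/Y$ there. Since $e^n\ge U^2\rho^{-2}L^{-C}$, \eqref{six} gives
$$\int_{D>Y}D\le L^Ce^n\big(T^{-\delta_0}+T^{-0.053}\big).$$

Put a stem $pwq$ in $\cB$ if the ball of radius $1/\rho$ about $\bs(pwq)$ has $\m$-measure
greater than $Y\rho^{-d-1}$. Then $D>Y$ on that ball, and this stem contributes at least
$c$ to the last integral. Summing over $p,q$ with \eqref{ends}, we get
$|\cB|\le U^2T^{-\delta_1}$ for $\delta_1=\frac12\min(\delta_0,0.05)$.

A ball of radius $1/(2\rho)$ that contains $\bs(pwq)$ for a stem outside $\cB$ has measure
at most $Y\rho^{-d-1}$. The ball $B$ is covered by $O(1)$ balls of this radius.
\end{proof}

Let $\cS$ be any set of stems, and write $|\cS|=\vartheta U^2$. Let $\tau\in K$ satisfy
$|\tau-\tau_0|\le T^{-1/2}$, and let $U\le V\le T$. In this paragraph and in the next lemma
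everything is evaluated at $\tau$, but the stems are still those defined at $\tau_0$. They
have $\sigma=2\log U+O(1)$ at $\tau$ as well.

For a cyclic path $\gamma$ beginning with a stem, let $f$ be its shortest prefix with
$\sigma(f)\ge\log V+2\log L$. Set $\bl^*(\gamma)=\bs(\gamma f)-\bs(f)$, with first
coordinate $\ell^*(\gamma)$. By Lemma \ref{close},
\begin{equation}\label{star}
|\bl^*(\gamma)-\bl(\gamma)|\le1/V .
\end{equation}
Let $\m_\cS$ be the measure with mass $\chi(\ell^*(\gamma)-t)$ at $\bl^*(\gamma)$ for each
cyclic path $\gamma$ whose stem is in $\cS$. Its total mass is $O(\vartheta T^4)$.

\begin{lemma}\label{high}
Let $\ep\in(0,1)$ and let $t$ be large in terms of $\ep$. If $T^\ep\le|\zeta|\le2V$ and
$|\lambda|\ge L^2|\xi|$, then
$$|\widehat\m_\cS(\zeta)|\le\vartheta^{1/2}\,T^{2+2\ep}\,V .$$
\end{lemma}

\begin{proof}
Set $n_1=\log(V^2/|\zeta|)+3\log L$. Write $\gamma=pw$, where $p$ is the shortest prefix
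with $\sigma(p)\ge n_1$. Then $f$ is a prefix of $p$, and is determined by $p$.

For fixed $p$, take $q=f$ and $n=t-\sigma(p)$. The condition that $pw$ is a cyclic path
restricts only the first letter and the last $k_0$ letters of the path $w$. So we have a
frame, and $\chi(\ell^*(\gamma)-t)=\chi_n(w)$.

Apply Theorem \ref{sqrt} with $\zeta_0=\zeta$. The set $\cE$ is empty. The word
$p\cdot{\rm head}(w)$ has $\sigma=2\log V+\log L+O(1)$, so it contains the stem. Hence the
condition on the stem says that ${\rm head}(w)$ lies in a set $\cA_p$, and by \eqref{count}
$$\sum_p|\cA_p|\le C\vartheta V^2L .$$
There are $O(e^{n_1})$ words $p$. By the Cauchy--Schwarz inequality,
$$|\widehat\m_\cS(\zeta)|\le T^\ep e^{(t-n_1)/2}\sum_p|\cA_p|^{1/2}
\le CT^\ep e^{t/2}(\vartheta V^2L)^{1/2},$$
which proves the lemma.
\end{proof}

Consider the closed geodesics whose length at $\tau_0$ lies in $[t-1,t+2]$. Call such a
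geodesic {\it regular} if the stem of its cyclic representative is not in $\cB$, and
{\it irregular} otherwise. {\bf Fix}
$$\delta=\min(\delta_1/4,\ 0.001).$$

\begin{lemma}\label{pairs}
For all large $t$ and all $\tau_0\in K$ the following hold.

{\rm (a)} There are at most $T^{5.925}$ pairs of regular geodesics such that, at $\tau_0$,
\begin{equation}\label{near}
|\ell(\gamma)-\ell(\gamma')|\le1/U,\qquad|\nabla\ell(\gamma)-\nabla\ell(\gamma')|\le1/\rho .
\end{equation}

{\rm (b)} If $\tau\in K$, $|\tau-\tau_0|\le T^{-1/2}$ and $u\in\R$, then at most
$T^{3-\delta_1/4}$ irregular geodesics satisfy $|\ell_\tau(\gamma)-u|\le2T^{-1+\delta}$.
\end{lemma}

\begin{proof}
(a) Let $\m=\m_\cS$, where $\cS$ is the set of stems outside $\cB$, $\tau=\tau_0$ and
$V=U$. We first show that every ball $B$ of radius $1/\rho$ satisfies
\begin{equation}\label{ball}
\m(B)\le CT^{4.001}\rho^{-d-1}.
\end{equation}
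Write $\gamma=pwq\gamma_1$, where $pwq$ is the stem. Lemma \ref{close} with the prefix $p$,
\eqref{size} with the middle word $q$, and \eqref{star} give
$$\bl^*(\gamma)=\bs(pwq)+\bs(q\gamma_1p)-\bs(q)-\bs(p)+O(1/\rho).$$
For fixed $p,q,\gamma_1$, the condition $\bl^*(\gamma)\in B$ therefore confines $\bs(pwq)$
to $O(1)$ balls of radius $1/\rho$. There are $O(T^4/U^2)$ choices of $\gamma_1$. Now
\eqref{ball} follows from Lemma \ref{stems} and \eqref{ends}.

By \eqref{star} and \eqref{fejer}, the number of pairs is at most
$$\frac C{U\rho^d}\int_{|\lambda|\le U,\ |\xi_j|\le\rho}|\widehat\m(\zeta)|^2\,d\zeta .$$
Where $|\lambda|\ge L^3\rho$, use Lemma \ref{high} with $\ep=1/(1000d)$. This region
contributes at most $CT^{4.001}U^2=CT^{5.921}$.

The remaining region lies in the cube of side $2L^3\rho$ centred at the origin. By
\eqref{fejer} and \eqref{ball}, the integral over this cube is at most
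$$L^C\rho^{d+1}\cdot T^4\cdot T^{4.001}\rho^{-d-1}=L^CT^{8.001}.$$
Since $U\rho^d=T^{2.08}$, this region contributes at most $L^CT^{5.921}$.

\medskip

(b) Take $\cS=\cB$, $V=T^{1-\delta}$ and $\ep=\delta_1/16$. Apply the first inequality in
\eqref{fejer} to the projection of $\m_\cS$ onto the first coordinate. Use the trivial bound
for $|\lambda|\le T^\ep$ and Lemma \ref{high} for larger $|\lambda|$. By \eqref{star}, the
number of geodesics is at most
$$\frac CV\int_{-V}^V|\widehat\m_\cS(\lambda,0)|\,d\lambda
\le CT^{3+\delta+\ep-\delta_1}+CT^{3+2\ep-\delta_1/2}\le T^{3-\delta_1/4}.$$
This proves the lemma.
\end{proof}

\section{Proofs of the main results}

We use the Selberg trace formula in the following form (\cite{Bu}, Ch.~9). For an even
function $G\in C_c^\infty(\R)$, with $\widehat G(r)=\int G(v)e^{irv}dv$,
\begin{equation}\label{trace}
\sum_j\widehat G(r_j)=(g-1)\int_\R\widehat G(r)\,r\tanh(\pi r)\,dr
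+\sum_\gamma\frac{\Lambda(\gamma)\,G(\ell(\gamma))}{2\sinh(\ell(\gamma)/2)} .
\end{equation}
We also use the Weyl bound $\#\{j:R\le r_j\le R+1\}=O(1+R)$ for $R\ge0$.

\begin{proof}[Proof of Theorem \ref{sub}]
We keep the notation of Sect.~5. Constants may now depend on $\delta$.

\medskip

{\bf Step 1: smoothing.} Set $h_0=T^{-1+\delta}$ and $h_1=T^{-1-\delta}$. Take smooth even
functions $\phi_0,\phi_1$ supported in $[-1,1]$, each with integral $1$. We require that
$\phi_1\ge0$ and that $\widehat\phi_0(\lambda)=1+O(|\lambda|^{2/\delta})$ near $0$, which
holds if enough moments of $\phi_0$ vanish. Set
$$Y_1={\bf1}_{[0,\infty)}*\big(h_1^{-1}\phi_1(\cdot/h_1)\big),\qquad
Y_0=Y_1*\big(h_0^{-1}\phi_0(\cdot/h_0)\big),\qquad\Theta=Y_1-Y_0 .$$
The function $\Theta$ is bounded and supported in $[-2h_0,2h_0]$, and
\begin{equation}\label{theta}
|\widehat\Theta(\lambda)|=|\lambda|^{-1}\,|\widehat\phi_1(h_1\lambda)|\,
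|1-\widehat\phi_0(h_0\lambda)| .
\end{equation}
For a function $Y$ write $P_Y(u)=\sum_\gamma\Lambda(\gamma)Y(u-\ell(\gamma))$. Since
$\phi_1\ge0$,
\begin{equation}\label{sandwich}
P_{Y_1}(u-h_1)\le\Psi_X(e^u)\le P_{Y_1}(u+h_1).
\end{equation}

Let $u\in I=[t-\frac12,t+\frac32]$. Apply \eqref{trace} with
$$G(v)=2\sinh(|v|/2)\,\chi_0(|v|)\,Y_0(u-|v|),$$
where $\chi_0$ is smooth, vanishes near $0$, and equals $1$ from the systole onwards. We
have $\|G\|_1+\|G'\|_1=O(T^2)$ and $\|G'''\|_1=O(T^2h_0^{-2})$. So for real $r$,
$$|\widehat G(r)|\le CT^2(1+|r|)^{-1}(1+h_0|r|)^{-2}.$$
The real $r_j$ and the integral in \eqref{trace} thus contribute $O(T^2/h_0)$. For
$s_j\in(1/2,1]$, since $\phi_0$ and $\phi_1$ are even,
$$\widehat G(r_j)=\int_\R Y_0(u-v)e^{s_jv}dv+O(T^2)
=\frac{e^{s_ju}}{s_j}\big(1+O(h_0^2)\big)+O(T^2).$$
Hence, for every surface,
\begin{equation}\label{smooth}
P_{Y_0}(u)=\sum_{1/2<s_j\le1}\frac{e^{s_ju}}{s_j}+O(T^{3-\delta}),\qquad u\in I .
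\end{equation}
It remains to bound $P_\Theta$.

\medskip

{\bf Step 2: localization.} Set $\eta=\rho T^{-1+3\delta}$. By \eqref{six},
$\eta\le T^{-0.8}$. Divide $K$ into equal cubes with side between $\eta$ and $2\eta$. Fix
one of them, $Q$, with centre $\tau_0$, and define regular geodesics using $\tau_0$. Set
$$S(\lambda,\tau)=\sum_{\gamma\ {\rm regular}}\Lambda_\tau(\gamma)e^{i\lambda\ell_\tau(\gamma)},
\qquad Z(\tau)=\int_\R|\widehat\Theta(\lambda)|\,|S(\lambda,\tau)|\,d\lambda .$$
Let $\tau\in Q$ and $u\in I$. By Lemma \ref{der}(c), each geodesic that contributes to
$P_\Theta(u)$ on $X_\tau$ has length in $[t-1,t+2]$ at $\tau_0$. Fourier inversion and Lemma
\ref{pairs}(b) give
\begin{equation}\label{rough}
\sup_{u\in I}|P_\Theta(u)|\le Z(\tau)+CLT^{3-\delta}.
\end{equation}

\medskip

{\bf Step 3: the mean square.} Let $T^{1-2\delta}\le M\le T^{1+2\delta}$. Write
$\lambda=M\lambda'$ and $\tau=\tau_0+\eta\tau'$. We bound the mean of $|S|^2$ over
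$[M,2M]\times Q$ by inserting a fixed smooth majorant in $(\lambda',\tau')$, supported where
$\lambda'\ge1/2$, and expanding the square.

For a pair $\gamma,\gamma'$ set $F=\ell(\gamma)-\ell(\gamma')$. In the variables $\lambda'$
and $\xi'=\lambda'\tau'$, the phase is
$$\lambda F(\tau)=MF(\tau_0)\,\lambda'+M\eta\,\nabla F(\tau_0)\cdot\xi'+R(\lambda',\xi').$$
Since $M\eta^2\le T^{-1/2}$, Lemma \ref{der}(c) shows that the derivatives of $R$ of each
order are bounded. Those of $\Lambda_\tau(\gamma)\Lambda_\tau(\gamma')$ are $O(L^2)$. So for
every $k$ the pair contributes at most
$$C_kL^2\big(1+M|F(\tau_0)|+M\eta|\nabla F(\tau_0)|\big)^{-k}.$$
We have $M/U\ge T^\delta$ and $M\eta/\rho\ge T^\delta$. Hence the pairs that violate
\eqref{near} contribute $O(1)$ in total. By Lemma \ref{pairs}(a), the mean of $|S|^2$ is at
most $T^{5.93}$.

Trivially $|S|\le CLT^4$. By \eqref{theta}, the frequencies with $|\lambda|$ outside
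$[T^{1-2\delta},T^{1+2\delta}]$ contribute $O(LT^2)$ to $Z$. Inside this range
$|\widehat\Theta(\lambda)|\le C/|\lambda|$, and $|S|$ is even in $\lambda$. Summing over
dyadic $M$ and using the Cauchy--Schwarz inequality, we obtain
$$\frac1{|Q|}\int_QZ(\tau)\,d\tau\le CL\,T^{2.965}.$$
Since $\delta\le0.001$, the set where $Z>T^{3-\delta}$ has measure at most $T^{-0.03}|Q|$.

\medskip

{\bf Step 4: the exceptional set.} We have $|\nabla S|\le CL^2(1+|\lambda|)T^4$. By
\eqref{theta}, $Z$ has Lipschitz constant at most $T^{5.01}$ on $Q$. Divide $Q$ into cubes
of side comparable to $T^{-2.1}$. If $Z>2T^{3-\delta}$ at one point of such a cube, then
$Z>T^{3-\delta}$ on all of it.

Let $K_t$ be the union, over all $Q$, of the sets $\{\tau\in Q:Z(\tau)>2T^{3-\delta}\}$. It
is covered by $O(T^{2.1d-0.03})$ cubes of side $O(T^{-2.1})$. Since
$$\sum_tT^{2.1d-0.03}\,T^{-2.1(d-0.01)}=\sum_te^{-0.009\,t/4}<\infty,$$
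the set of $\tau$ lying in infinitely many $K_t$ has Hausdorff dimension at most $d-0.01$.

Let $\tau\in K$ be outside this set, let $t$ be large, and let $u\in[t,t+1]$. Replacing $u$
by $u\pm h_1$ changes the main term in \eqref{smooth} by $O(T^{3-\delta})$. So
\eqref{sandwich}, \eqref{smooth} and \eqref{rough} give $E_{X_\tau}(e^u)=O(LT^{3-\delta})$.
This is \eqref{err} with $\delta/5$ in place of $\delta$. Finally, cover $\cN$ by the
interiors of countably many cubes $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\cN=\cT_g$ in Theorem \ref{sub}. Its dimension $6g-6$ is at least $6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Non-primitive geodesics contribute $O(x^{1/2})$ to $\Psi_X(x)$, so (a) follows by partial
summation. Part (b) follows by subtracting, since only one $s_j$ equals $1$.

For (c), write $x=e^u$. Take $\psi\in C_c^\infty(-1,1)$ with $\psi(0)=1$, and set
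$$G_0(v)=\frac{\psi(v)}{2\pi}\int_0^Te^{-irv}\,dr,\qquad G(v)=G_0(|v|-u).$$
Then $\|G_0\|_1+\|G_0'\|_1=O(T\log T)$. Also
$\widehat G(r)=x^{ir}\widehat G_0(r)+x^{-ir}\widehat G_0(-r)$, where $\widehat G_0$ is the
convolution of ${\bf1}_{[0,T]}$ with a fixed Schwartz function of integral $1$. By the Weyl
bound, the real $r_j\ge0$ contribute $\sum_{0\le r_j\le T}x^{ir_j}+O(T)$ to \eqref{trace}.

The integral in \eqref{trace} is a constant multiple of $\int G'(v)/\sinh(v/2)\,dv$, so it
is $O(T\log T)$. The sum over geodesics is $\int G(v)(2\sinh(v/2))^{-1}d\Psi_X(e^v)$. In
this integral the main terms of $\Psi_X$ give the terms $\widehat G(r_j)$ with $s_j>1/2$, up
to $O(T\log T)$. After an integration by parts, $E_X$ contributes
$O(x^{1/4-\delta}T\log T)$.
\end{proof}

\section{Proof of Lemma \ref{ld}}

\subsection{The gradient does not concentrate}

Fix $\tau\in K$ and a unit vector $\theta\in\R^d$.

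\begin{lemma}\label{nondeg}
There is no constant $b$ such that $\theta\cdot\nabla\ell(\gamma)=b\,\ell(\gamma)$ at $\tau$
for all $\gamma\ne1$.
\end{lemma}

\begin{proof}
Take non-commuting $\alpha,\beta\in\Gamma$. Let $(\beta_{jk})$ be the matrix of $\beta$ in
an eigenbasis of $\alpha$ that depends smoothly on the parameter, with the expanding vector
first. No entry vanishes, since $\beta$ cannot map a fixed point of $\alpha$ to a fixed
point of $\alpha$. From $|\tr\gamma|=2\cosh(\ell(\gamma)/2)$ we get
$$\ell(\alpha^k\beta)=k\ell(\alpha)+2\log|\beta_{11}|
+\frac{2\beta_{12}\beta_{21}}{\beta_{11}^2}\,e^{-k\ell(\alpha)}+\cdots,$$
where the remaining terms and their gradients are $O(ke^{-2k\ell(\alpha)})$.

Suppose that $b$ exists, and apply $\theta\cdot\nabla-b$ to this expansion. The left side
and the first term vanish. Letting $k\to\infty$ shows that the second term vanishes too.
Then the coefficient of $ke^{-k\ell(\alpha)}$ shows that $\theta\cdot\nabla\ell(\alpha)=0$.
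Hence $b=0$, and all lengths have zero derivative in the direction $\theta$. This is
impossible, because the differentials of the length functions span the cotangent space of
$\cT_g$ \cite{Wo}.
\end{proof}

\begin{lemma}\label{anti}
For every $A\ge1$, the quantity
$$Q_A(u)=e^{-u}\sup_{z\in\R}\#\{\gamma\in\Gamma:\ |\sigma(\gamma)-u|\le A,\
|\theta\cdot\nabla\sigma(\gamma)-z|\le A\}$$
tends to $0$ as $u\to\infty$.
\end{lemma}

\begin{proof}
For small $v$, choose diffeomorphisms of $\HH$ that fix $i$ and conjugate the holonomy at
$\tau$ to the holonomy at $\tau+v\theta$. We choose them smooth in $v$ and equal to the
identity at $v=0$. Pulling back the hyperbolic metric gives metrics $g_v$ on $X_\tau$. On
the unit tangent bundle set $F(y)=\frac12\partial_vg_v(y,y)|_{v=0}$.

By the first variation formula, the integral of $F$ over a closed geodesic $\gamma$ is
$\theta\cdot\nabla\ell(\gamma)$. Its integral over the segment from $i$ to $\gamma i$ is
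$\theta\cdot\nabla\dist(i,\gamma i)=\theta\cdot\nabla\sigma(\gamma)+O(1)$. By Lemma
\ref{nondeg}, $F$ is not cohomologous to a constant.

Let $F_u(y)$ be the integral of $F$ over the orbit segment of length $u$ starting at $y$. We
use the central limit theorem for the geodesic flow \cite{Rt}: with respect to the Liouville
probability measure, $(F_u-u\int F)/\sqrt u$ converges in law to a Gaussian. By Liv\v sic's
theorem \cite{Li}, the variance is positive when $F$ is not cohomologous to a constant.
Hence for every fixed $A'$, the measure of $\{|F_u-z|\le A'\}$ tends to $0$, uniformly in $z$.

For each $\gamma$ counted in $Q_A(u)$, consider the unit vectors based within distance $1$
of $i$ whose geodesic at time $u$ is within distance $A+3$ of $\gamma i$. This set has
measure at least $ce^{-u}$. The projections of these sets to the unit tangent bundle of
$X_\tau$ have multiplicity $O_A(1)$. Geodesic segments with nearby endpoints are
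exponentially close away from their ends. So $F_u=z+O_A(1)$ on all of these sets, and the
lemma follows.
\end{proof}

\subsection{Counting the exceptional paths}

We first prove Lemma \ref{ld} for fixed $(\tau,\theta)$. Let $R$ be a large constant, and
let $L$ be large in terms of $R$. Cut a path with $\sigma(w)\le n$ into blocks,
$w=b_1\cdots b_M$. For $k<M$, the word $b_1\cdots b_k$ is the shortest prefix with
$\sigma\ge kR$, and $b_M$ is what remains. Then $M\le n/R+2$ and $\sigma(b_k)\le R+C$.

Suppose that a subword $\nu$ satisfying \eqref{res} ends in $b_k$. Put
$w'=b_1\cdots b_{k-1}$. The prefix of $w$ that ends with $\nu$ can be written as
$$w'b'=w''\nu,$$
where $b'$ is a prefix of $b_k$. Since $n_0\ge\ep L$, the word $w''$ is a prefix of $w'$.
Let $j=\lfloor\sigma(b')\rfloor$. By \eqref{add},
$$\sigma(w'')=\sigma(w')+j-n_0+O(A).$$
So $w'$ and $j$ determine $w''$ up to $O(A)$ letters, and hence determine
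$\nabla\sigma(w'')$ up to $O(A)$. By Lemma \ref{der}(b) and \eqref{res},
\begin{equation}\label{hit}
|\theta\cdot\nabla\sigma(b')-z(w',j)|\le A',
\end{equation}
where $A'=CA$ and the number $z(w',j)$ does not depend on $b_k$.

Given $w'$, call an integer $j$ a {\it hit} of a path $b$ if $b$ has a prefix $b'$ that
satisfies $\lfloor\sigma(b')\rfloor=j$ and \eqref{hit}. Each hit of a block accounts for
$O(A)$ subwords $\nu$. So a path counted in Lemma \ref{ld} has at least $\ep'L$ hits in its
blocks, where $\ep'=c\ep/A$.

Call a block {\it rich} if it has at least $\ep'R/14$ hits. Since $MR\le7L$, the other
blocks have at most $\ep'L/2$ hits in total. Every block has at most $2R$ hits. So at least
$\ep'L/(4R)$ blocks are rich.

For given $w'$ there are at most $Ce^R$ possible next blocks. At most
$CQ_{A'}(j)e^j\cdot Ce^{R-j}$ of them have $j$ as a hit. Hence at most $\omega e^R$ of them
are rich, where
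$$\omega=\frac C{\ep'R}\sum_{0\le j\le2R}Q_{A'+1}(j).$$
By Lemma \ref{anti}, $\omega\to0$ as $R\to\infty$. We now choose $M$, then the positions of
the rich blocks, and then the blocks in order. For $\omega<1$, the number of paths is at
most
$$\sum_{M\le n/R+2}(2Ce^R)^M\,\omega^{\ep'L/(4R)}
\le Ce^{n+2R}\big(C\omega^{\ep'/4}\big)^{L/R}.$$
Fix $R$ so that $C\omega^{\ep'/4}\le e^{-2}$. For large $L$ the count is then at most
$e^{n-L/R}$.

It remains to get uniformity in $(\tau,\theta)$. Only finitely many group elements enter the
definition of $\omega$. So for $j\le2R$, the value of $Q_{A'}(j)$ at any nearby pair
$(\tau',\theta')$ is at most the value of $Q_{A'+1}(j)$ at $(\tau,\theta)$. Thus the same $R$
works on a neighbourhood of $(\tau,\theta)$. The lemma follows from the compactness of
$K\times S^{d-1}$.
\hfill\rule{6pt}{6pt}

\section{Appendix: Proof of Lemma \ref{der}}

Write $\gamma=a_1\cdots a_n$ as a geodesic word. Differentiate this product $k$ times in
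$\tau$, and apply \eqref{add} to the factors that are not differentiated. This gives
\begin{equation}\label{leib}
\|\nabla^k\gamma_\tau\|\le C_k\,n^k\,\|\gamma_\tau\| .
\end{equation}
In particular $|\nabla\sigma(\gamma)|\le Cn\le C\sigma(\gamma)$.

Let $\partial$ be a partial derivative in $\tau$. Then
$\partial\gamma=\sum_jP_j(\partial a_j)Q_j$, where $P_j=a_1\cdots a_{j-1}$ and
$Q_j=a_{j+1}\cdots a_n$. By \eqref{add}, $\|P_j\|\,\|Q_j\|\asymp\|\gamma\|$. Put
$\ep_j=e^{-cj}+e^{-c(n-j)}$. The matrices $N_{P_j}$ and $N_{Q_j}$ are within $O(\ep_j)$ of
matrices of rank one. So the linear map $A\mapsto N_{P_j}AN_{Q_j}$ is within $O(\ep_j)$ of a
linear map of rank one.

This map sends $a_j$ to a multiple of $\gamma$ of norm at least $c$. It therefore sends
$\partial a_j$ to within $O(\ep_j)$ of the line $\R\gamma$. Since $\sum_j\ep_j\le C$, the
component of $\partial\gamma$ orthogonal to $\gamma$ is $O(\|\gamma\|)$. That component
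equals $\|\gamma\|\,\partial N_\gamma$, which proves (a).

For (b), note that
$\sigma(\alpha\beta)-\sigma(\alpha)-\sigma(\beta)=\log\|N_\alpha N_\beta\|^2$, and that
$\|N_\alpha N_\beta\|\ge c$ by \eqref{add}. Now apply (a).

For (c), we may ignore finitely many conjugacy classes and assume that $\gamma$ is cyclic.
Then $\ell(\gamma)=\sigma(\gamma)+O(1)$, so $|\tr\gamma_\tau|\ge c\|\gamma_\tau\|$ and
$n\le C\ell(\gamma)$. Also $|\tr\gamma_\tau|\ge2+c$. Differentiate
$\ell=2\,{\rm arccosh}(|\tr\gamma_\tau|/2)$ and use \eqref{leib}.
\hfill\rule{6pt}{6pt}

\end{document}
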